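\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}

\begin{document}

\title[Garabedian's laws and rigidity of long cavities]{Garabedian's Laws and Rigidity of Long Axially Symmetric Cavities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We apply the \emph{potential theoretic reduction} of Li, Lin, Weiss and Xie to a singular limit: finite axially symmetric cavities in an ideal fluid whose cavitation number $\sigma$ tends to zero.

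In 1956 Garabedian derived formulas for the width and the length of such a cavity in terms of $\sigma$ and the drag. They have become basic tools in the study of supercavitation, but their derivations approximate the unknown free surface without controlling the error.

We prove both formulas, show that the cavity is asymptotically an ellipsoid, and obtain \emph{universal expansions to every logarithmic order}. We also prove \emph{rigidity beyond all orders}: the drag and the cavitation number determine the cavity up to an error which is a power of $\sigma$, whatever the shapes of the obstacle and of the closing body. Finally, we give one formula for the free surface at all scales larger than the obstacle. It joins Levinson's profile to Garabedian's ellipsoid.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The potential theoretic reduction in a singular limit}

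Li, Lin, Weiss and Xie \cite{LLWX} recently introduced a way to find the asymptotic shape of a free surface without a monotonicity formula. They split Green's representation into a head, a tail, and a window around the singularity of the kernel. The window contributes a local term multiplied by a large logarithm. Crude bounds on the other terms give a one-sided growth estimate. With this estimate the representation becomes a perturbed integral equality in one variable, and a Tauberian step extracts the asymptotics.

In this way they proved that an infinite axially symmetric cavity grows like $r^{1/2}(\log r)^{-1/4+o(1)}$, as predicted by Levinson \cite{Lev}. The method has a precursor in \cite[Section~4]{EFW}, and Kriventsov and Weiss \cite{KW} have applied it to the radial Stefan problem.

These works study one solution near one point, possibly at infinity. We use the method for a degenerating family of solutions. The estimates must then be uniform over an unbounded range of scales. Moreover, the reduced problem is a boundary value problem, and its boundary conditions have to be recovered from regions in which the surface is not slender.

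\subsection{Finite cavities}

When the pressure in a cavity is lower than the pressure at infinity, the cavity has finite length. In Riabouchinsky's model it is closed by the mirror image of the obstacle \cite{Bre,Gil}. We allow other closing bodies as well.

Let $t$ be the axial coordinate in $\mathbb R^3$ and $\rho$ the distance from the axis. The obstacle, the cavity and the closing body form a compact solid of revolution $K$. Its meridian $\gamma=N_-\cup\Gamma\cup N_+$ is a simple piecewise $C^1$ arc which meets the axis exactly at its endpoints. We orient it from left to right and denote arc length by $s$. The free boundary is
\[
\Gamma=\{(t,g(t)):|t|<\ell\},\qquad 0<g\in C([-\ell,\ell])\cap C^\infty((-\ell,\ell)).
\]
The fixed boundaries are monotone arcs: $t$ is non-decreasing on both, and $\rho$ is non-decreasing on the nose $N_-$ and non-increasing on the closure $N_+$.

The velocity potential $\phi$ is axially symmetric, of class $C^1$ in the closure of $\Omega=\mathbb R^3\setminus K$, and smooth up to $\Gamma$. It solves
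\begin{equation}\label{pde}
\begin{cases}
\Delta\phi=0&\text{in }\Omega,\\
\partial_\nu\phi=0&\text{on }\partial K,\\
q:=\partial_s\phi=1&\text{on }\Gamma,\\
\nabla\phi\to(U,0,0)&\text{at infinity},
\end{cases}
\end{equation}
where $U>0$. The \emph{cavitation number}, the \emph{drag} and the \emph{middle radius} are
\[
\sigma:=\frac1{U^2}-1,\qquad D:=\pi\int_{N_-}(1-q^2)\rho\dd\rho,\qquad b:=g(0).
\]
The existence theory for such flows goes back to Garabedian, Lewy and Schiffer \cite{GLS}; see also \cite{Bro,Gil}. Our proofs do not depend on how a flow was constructed.

Following the semi-empirical work of Reichardt \cite{Rei}, Garabedian \cite{Gar} arrived at the laws
\begin{equation}\label{gar}
b^2\sim\frac{2D}{\pi\sigma},\qquad \ell^2\sim\frac{2D}{\pi\sigma^2}\log\frac1\sigma\qquad\text{as }\sigma\to0.
\end{equation}
They are usually written with $C_D\rho_0^2=2D/(\pi U^2)$ in place of $2D/\pi$, where $\rho_0$ is the radius of the nose and $C_D$ its drag coefficient. Garabedian's derivation replaces the cavity by a slender spheroid.

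Slender body theory and matched asymptotic expansions later gave an integro-differential equation for the profile and the first corrections to \eqref{gar}; see Serebryakov \cite{Se1,Se2}. These calculations are formal. It is also a working principle of the applied literature that a long cavity depends on the obstacle only through its drag \cite{Log,Rei}. Numerical solutions for the disk are discussed in \cite{Guz}.

We know of no proof of \eqref{gar} or of this principle, even for the disk. The rigorous growth estimates in \cite{CF,Lev,LLWX}, and the planar ones in \cite{Zha}, concern a single infinite cavity.

\subsection{Main results}

Let $a$ be the larger of the lengths of $N_-$ and $N_+$, and fix $M\ge1$. We make the following assumptions throughout.
\begin{enumerate}
\item The pressure on the fixed boundary is at least the cavity pressure:
\begin{equation}\label{H1}
0\le q\le1\quad\text{on }N_-\cup N_+.
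\end{equation}
\item The fixed boundaries are short compared with the cavity and are controlled by the drag:
\begin{equation}\label{H2}
a\le\ell,\qquad a^2\le MD.
\end{equation}
\end{enumerate}
We shall see that then $\sigma>0$, and that $\sigma\to0$ if and only if $\ell/a\to\infty$. We write
\[
\delta:=\frac b\ell,\qquad \Lambda:=\log\frac1\delta,\qquad A(x):=\frac{g(\ell x)^2}{b^2}\quad(|x|\le1).
\]
Each theorem below holds for all $\sigma$ smaller than a constant depending only on $M$, and the constants in $O(\cdot)$ are absolute. In Theorem~\ref{T2} both may also depend on $n$.

\begin{theorem}[Garabedian's laws]\label{T1}
Let $L:=\log(1/\sigma)$. Then $A(x)=1-x^2+O(1/L)$ uniformly on $[-1,1]$, and
\begin{align*}
b^2&=\frac{2D}{\pi\sigma}\left[1+\frac{2\log2-1}{L}+O\Big(\frac{\log L}{L^2}\Big)\right],\\
\ell^2&=\frac{2D}{\pi\sigma^2}\left[L+\log L+2\log2-2+O\Big(\frac{\log L}{L}\Big)\right].
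\end{align*}
\end{theorem}

\begin{theorem}[Expansion to all orders]\label{T2}
There are universal numbers $\mu_j,c_j$ and universal even functions $P_j\in C([-1,1])$ such that, for every $n\ge1$,
\begin{gather*}
A=\sum_{j=0}^n\frac{P_j}{\Lambda^j}+O(\Lambda^{-n-1})\quad\text{uniformly on }[-1,1],\qquad \max A=1+O(\Lambda^{-n-1}),\\
\frac{\sigma}{2\delta^2}=\Lambda+\sum_{j=0}^{n-1}\frac{\mu_j}{\Lambda^j}+O(\Lambda^{-n}),\qquad
\frac{D}{\pi b^2\delta^2}=\Lambda+\sum_{j=0}^{n-1}\frac{c_j}{\Lambda^j}+O(\Lambda^{-n}).
\end{gather*}
The first coefficients are $\mu_0=-\frac12$, $c_0=-\log2$, $P_0=1-x^2$ and
\[
P_1=x^2\log2-\tfrac12\big[(1+x)\log(1+x)+(1-x)\log(1-x)\big].
\]
\end{theorem}

\begin{theorem}[Rigidity beyond all orders]\label{T3}
There is an absolute constant $\kappa>0$ with the following property. Consider two flows with the same $\sigma$, possibly with different noses and closures, and mark the data of the second by a tilde. Then
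\[
\frac{\ell/\sqrt D}{\tilde\ell/\sqrt{\tilde D}}=1+O(\sigma^\kappa),\qquad
\frac{b/\sqrt D}{\tilde b/\sqrt{\tilde D}}=1+O(\sigma^\kappa),\qquad
\max|A-\tilde A|=O(\sigma^\kappa).
\]
\end{theorem}

Near the ends $A$ is small, and uniform estimates say little about it. The last theorem controls the relative error.

\begin{theorem}[The profile at all scales]\label{T4}
There is $r_M$, depending only on $M$, such that whenever $r:=\ell-|t|\ge r_Ma$,
\[
g(t)^2=\sqrt{\frac{8D}{\pi}}\;\frac{\ell^2-t^2}{2\ell\sqrt{\log(r/a)}}\left[1+O\Big(\frac1{\sqrt{\log(r/a)}}\Big)\right].
\]
\end{theorem}

\begin{remark}
Every Riabouchinsky flow with $\ell\ge a$ past a disk or a circular cone satisfies our assumptions, with $M$ depending only on the angle of the cone; see Lemma~\ref{examples}. The bound $q\le1$ is Brillouin's condition, which is also assumed in \cite{LLWX}. The bound $q\ge0$ always holds, since the Stokes stream function is nonnegative by the maximum principle. We need neither convexity of the nose nor a minimizing property.
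\end{remark}

\begin{remark}
The coefficients $\mu_0$, $c_0$ and $P_1$ are the first corrections of formal slender body theory \cite{Se1,Se2}, so for them only the proof is new. For $a\ll r\ll\ell$, Theorem~\ref{T4} gives Levinson's profile $g\sim(8D/\pi)^{1/4}r^{1/2}(\log(r/a))^{-1/4}$. As in \eqref{gar}, the drag is a parameter; we do not compute it from the nose.
\end{remark}

\subsection{Ideas of the proof and organization of the paper}

Section~\ref{S2} contains identities for the drag, the concavity of $g$, and estimates for the operator $\cT$ which appears in the reduced equation.

In Section~\ref{S3} we evaluate Green's formula on the axis, as in \cite{EFW}, rather than on the free surface, as in \cite{LLWX}. After integration along the axis the kernel becomes the distance function, which is convex. Subtracting a tangent line therefore leaves a \emph{nonnegative} kernel. In Section~\ref{S4} this sign lets us discard the tail and prove an initial growth estimate, uniformly in the flow.

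In Section~\ref{S5} we derive two perturbed integral equalities. Away from the ends, $\Lambda A+\cT A$ is a quadratic polynomial up to a power of $\delta$. The second equality holds down to the scale of the nose. It yields a refined growth estimate, which supplies the boundary conditions for the first.

The operator $\cT$ is nonlinear, nonlocal, and involves $A'$. On concave profiles, however, it turns a uniform difference $E$ into a difference of order $E\log(1/E)$, away from the endpoints. The term $\Lambda A$ dominates this loss until $E$ is a small power of $\delta$. This is the stability estimate of Section~\ref{S6}, from which Theorems~\ref{T1}--\ref{T3} follow. Theorem~\ref{T4} is proved by a Tauberian step, run from the middle of the cavity towards its ends.

\subsection{Notation}

By scaling we assume from now on that $a=1$. Thus $\ell\ge1$ and $1/M\le D\le\pi/2$. The letter $C$ denotes absolute constants, and ``for large $\ell$'' means for $\ell$ larger than a constant depending on $M$. The normal $\nu$ points into the fluid. On $\gamma$ we write $X=(t,\rho)$ and $\mathrm d\phi=q\dd s\ge0$. We also set
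\[
\mu:=\frac{1-U}{\delta^2},\qquad d(x):=1-|x|,\qquad w(x):=1-x^2.
\]

Near the nose we use the coordinate $r=t+\ell$. In this coordinate we write
\[
X=(r,\rho),\qquad f(r):=g(r-\ell),\qquad m(r):=\frac{f(r)^2}{r},\qquad\lambda(r):=\log\frac r{f(r)}.
\]
Note that $\lambda(\ell)=\Lambda$, $m(\ell)=b\delta$ and $(1-U)\ell=\mu\,m(\ell)$.

\section{Preliminaries}\label{S2}

\subsection{Identities for the drag}

The next lemma combines d'Alembert's paradox with the classical relation between drag, volume and virtual mass; compare \cite{Gar}.

\begin{lemma}\label{virial}
We have $\pi\int_{N_+}(1-q^2)\rho\,|\mathrm d\rho|=D$, and
\begin{equation}\label{vir}
4D\ell\le3(1-U^2)|K|,\qquad 4D\ell=3\pi\int_\Gamma\rho^2(\mathrm dt-U\dd s)+O(1).
\end{equation}
In particular $U<1$.
\end{lemma}

\begin{proof}
The harmonic function $v=\phi-Ut$ has zero flux through $\partial K$. After adding a constant we therefore have $v=O(|X|^{-2})$ and $\nabla v=O(|X|^{-3})$ at infinity. On $\partial K$ we have $\nabla v=qX_s-Ue_1$ and $\nu=(-\rho_s,t_s)$. With $I:=\pi\int_\gamma\rho^2\dd\phi$, it follows that
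\begin{equation}\label{energy}
0\le\int_\Omega|\nabla v|^2=U\int_{\partial K}v\,\nu_1=UI-U^2|K|.
\end{equation}

The field $F_\xi=2(\xi\cdot\nabla v)\nabla v-|\nabla v|^2\xi$ has divergence $0$ for $\xi=e_1$ and $-|\nabla v|^2$ for $\xi=X$. On $\partial K$,
\[
F_{e_1}\cdot\nu=(U^2-q^2)\nu_1,\qquad F_X\cdot\nu=-q^2X\cdot\nu+2Uq\rho+U^2(2t\nu_1-X\cdot\nu).
\]
The first field gives $\int_\gamma(1-q^2)\rho\dd\rho=0$, which is the first claim. The second gives
\[
\int_\Omega|\nabla v|^2=-\int_{\partial K}q^2X\cdot\nu+4UI-U^2|K|.
\]
Comparing with \eqref{energy}, we find $\int_{\partial K}q^2X\cdot\nu=3UI$. Hence
\[
2\pi\int_{N_-\cup N_+}(1-q^2)\rho\,(\rho\dd t-t\dd\rho)=3(|K|-UI)=3\pi\int_\gamma\rho^2(\mathrm dt-U\dd\phi).
\]
On $N_\pm$ we have $\ell\le|t|\le\ell+1$, $\rho\le1$, $\mathrm dt\ge0$ and $-t\dd\rho\ge0$. So the left-hand side lies between $4D\ell$ and $4D\ell+C$. Since $I\ge U|K|$ by \eqref{energy}, both statements in \eqref{vir} follow.
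\end{proof}

By the lemma, the reflected flow $-\phi(-t,\rho)$ satisfies our assumptions with the same $D$. Every estimate near the nose thus holds near the closure as well.

\subsection{Concavity of the free boundary}

The following argument is classical; see also \cite[Section~2]{LLWX}.

\begin{lemma}
The function $g$ is concave.
\end{lemma}

\begin{proof}
The subharmonic function $|\nabla\phi|^2$ is at most $1$ on $\partial K$ and at infinity, hence in $\Omega$. It equals $1$ on $\Gamma$, where $\nabla\phi=X_s$. Therefore on $\Gamma$
\[
0\ge\tfrac12\partial_\nu|\nabla\phi|^2=\nu\cdot X_{ss}=g''(1+g'^2)^{-3/2}.\qedhere
\]
\end{proof}

Concavity and positivity imply that $g\le2b$, that $f(r)/r$ is non-increasing, and that
\begin{equation}\label{fconc}
f(r)\le2f(y)\quad(r\le y\le\ell),\qquad |f'(r)|\le\frac{3f(r)}r\quad(r\le\tfrac32\ell).
\end{equation}
In particular $|K|\le16\pi b^2\ell$, and \eqref{vir} gives
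\begin{equation}\label{blow}
b^{-2}\le CM(1-U).
\end{equation}

Let $\cC$ be the set of functions $A=G^2$, where $G\ge0$ is continuous and concave on $[-1,1]$ and $G(0)=1$. The profile of a cavity belongs to $\cC$. Every element of $\cC$ satisfies
\begin{equation}\label{Gconc}
G\le2,\qquad|G'|\le\frac Gd,\qquad\int_{-1}^1|G'|\le4,\qquad|A(\xi)-A(x)|\le\frac{16|\xi-x|}{d(x)}.
\end{equation}
For the last bound, use $|A'|\le8/d$ if $|\xi-x|\le d(x)/2$, and $0\le A\le4$ otherwise.

\subsection{Auxiliary estimates}

The window integrals will be computed from the elementary formula
\begin{equation}\label{window}
2\int_0^T\big(\sqrt{\tau^2+c^2}-\tau\big)\dd\tau=c^2\Big[\log\frac{2T}c+\frac12+O\Big(\frac{c^2}{T^2}\Big)\Big],\qquad0<c\le T.
\end{equation}
For $A=G^2\in\cC$ we define
\[
\cT A:=\Phi(A)+\cL A+\cJ(G'^2),\qquad \Phi(A):=\frac A2\Big(1+\log\frac{4w}A\Big),
\]
where
\[
\cL u(x):=\frac12\int_{-1}^1\frac{u(\xi)-u(x)}{|\xi-x|}\dd\xi,\qquad\cJ u(x):=\int_0^x(x-\xi)u(\xi)\dd\xi.
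\]
By \eqref{Gconc}, $|\cT A|\le C$ on $[-\frac12,\frac12]$.

\begin{lemma}\label{diff}
Let $A,\tilde A\in\cC$ and $\max|A-\tilde A|\le E$, where $0<E\le4$.
\begin{enumerate}
\item[(i)] There is an absolute constant $C_0$ such that on $(-1,1)$
\[
|\cT A-\cT\tilde A|\le C_0E\log\frac8{E\,d}.
\]
\item[(ii)] If $0<h\le E\le\frac12$ and $A,\tilde A\le C_1(d+h)$, then
\[
\Big|\int_{\{d\ge h\}}(A'^2-\tilde A'^2)\Big|\le C(C_1)\,E\log\frac8E.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The bound for $\Phi$ follows from $d\le w\le1$ and the modulus of continuity of $u\log u$ on $[0,4]$. For $\cL$, put $e=A-\tilde A$. By \eqref{Gconc},
\[
|e(\xi)-e(x)|\le\min\{2E,\,32|\xi-x|/d(x)\},
\]
and it suffices to split the integral at $|\xi-x|=Ed(x)/4$.

For $\cJ$ we may assume $x\ge0$. Let $F=G+\tilde G$ and $Q=G-\tilde G$. Then $F$ is concave, $Q(0)=0$ and $|Q|\le E/F$. Integration by parts gives
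\[
|\cJ(F'Q')(x)|=\Big|\int_0^xQ\,\big(F'\dd\xi-(x-\xi)\dd F'\big)\Big|\le E\int_0^x\frac{|F'|\dd\xi+(1-\xi)|\mathrm dF'|}{F}.
\]
Consider the interval $2^{-j-1}\le1-\xi\le2^{-j}$. Since $|F'|\le F/d$, the function $F$ varies there by at most a factor $2$, and the monotone function $F'$ has variation at most $C2^j\min F$. So each such interval contributes at most $C$ to the last integral. At most $C\log(2/d(x))$ of them meet $[0,x]$.

(ii) On $\{d\ge h\}$ we have $A\le2C_1d$, hence $|A'|\le2A/d\le4C_1$. As in (i), the variation of $A'=2GG'$ on the part of a dyadic interval lying in $\{d\ge h\}$ is at most $C\sup(A/d)\le CC_1$. The same holds for $\tilde A$. Thus $\{h\le d\le E\}$ contributes at most $C(C_1)E$. On $\{d\ge E\}$ we integrate $(A'+\tilde A')e'$ by parts and sum over the dyadic intervals.
\end{proof}

\section{A potential identity for finite cavities}\label{S3}

For a point $Y=(y,0)$ of the axis put $R=R(y,X):=|X-Y|$. The second identity below is Landweber's integral equation for bodies of revolution \cite{Lan}. It is useful here because the density $\mathrm d\phi=\mathrm ds$ is known on $\Gamma$.

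\begin{proposition}\label{potential}
There are constants $\alpha,\beta$ such that, for all axis points $Y$ in the interior of $K$,
\begin{equation}\label{landweber}
\int_\gamma R\dd\phi=Uy^2+\alpha+\beta y,\qquad\int_\gamma\frac{\rho^2}{R^3}\dd\phi=2U.
\end{equation}
\end{proposition}

\begin{proof}
Apply Green's formula with the kernel $1/R$ to $\phi-Ut$ in $\Omega$ and to $Ut$ in $K$. Since $\partial_\nu\phi=0$, the two formulas combine to
\[
Uy=\frac1{4\pi}\int_{\partial K}\phi\,\frac{(X-Y)\cdot\nu}{R^3}=\frac12\int_\gamma\phi\dd\Big(\frac{t-y}R\Big).
\]
The quotient $(t-y)/R=-\partial_yR$ equals $\mp1$ at the endpoints of $\gamma$. Integration by parts therefore gives $2Uy=\mathrm{const}+\int_\gamma\partial_yR\dd\phi$. Integrating this in $y$ gives the first identity, and differentiating it gives the second.
\end{proof}

We now pass to the coordinate $r$ and subtract from $R$ its tangent line at $y=0$. This plays the role of the generalized kernel in \cite{EFW,LLWX}. For $0<y<2\ell$ let
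\begin{equation}\label{kdef}
k(y,X):=R-|X|+\frac{yr}{|X|}=\int_0^y(y-y')\frac{\rho^2}{R(y',X)^3}\dd y'\ge0.
\end{equation}
From \eqref{landweber}, Tonelli's theorem and Fatou's lemma we obtain
\begin{equation}\label{kid}
\int_\gamma k(y,X)\dd\phi=Uy^2,\qquad\int_\gamma\frac{\rho^2}{|X|^3}\dd\phi\le2.
\end{equation}
We shall use the decomposition
\begin{equation}\label{ksplit}
k=\big(R-|y-r|\big)+2(y-r)_+-\big(|X|-r\big)-y\Big(1-\frac r{|X|}\Big).
\end{equation}

Proposition~\ref{potential} also lets us check our assumptions in the classical examples.

\begin{lemma}\label{examples}
Let $\phi$ solve \eqref{pde}, without assuming \eqref{H1} or \eqref{H2}.
\begin{enumerate}
\item[(i)] If $N_-$ and $N_+$ are line segments, then $|q|\le1$.
\item[(ii)] If \eqref{H1} holds and $N_-$ meets the axis at a positive angle, then $D\ge c(N_-)>0$, where $c(N_-)$ depends only on the shape of the nose.
\end{enumerate}
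\end{lemma}

\begin{proof}
(i) If $\sup|\nabla\phi|$ were not attained, then $U-\partial_t\phi$ would be a positive harmonic function in $\Omega$ decaying like $|X|^{-3}$. Comparison with $1/|X|$ excludes this. So the supremum is attained, necessarily on $\partial K$. At the two tips $\nabla\phi=0$ by symmetry and the boundary condition. In the interior of the segments $\partial_\nu|\nabla\phi|^2=2q^2\,\nu\cdot X_{ss}=0$, so Hopf's lemma excludes a maximum there. Hence the maximum lies on $\overline\Gamma$.

(ii) The inequality in \eqref{vir} uses only \eqref{H1}, and it gives $U\le1$. Let $X_0$ be the tip of the nose and $p=\rho^2/|X-X_0|^3$. Letting $Y\to X_0$ in \eqref{landweber}, we get $\int_{N_-}pq\dd s\le2$. Near $X_0$ the weight $p$ is comparable to $1/|X-X_0|$, which is not integrable. So there is a compact arc $N'\subset N_-\setminus\{X_0\}$, depending only on the nose, on which $\rho_s>0$ and $\int_{N'}p\dd s\ge3$. Then $\int_{N'}(1-q)p\dd s\ge1$, and $D\ge\pi\min_{N'}(\rho\rho_s/p)$.
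\end{proof}

\section{A uniform initial growth estimate}\label{S4}

\begin{proposition}\label{initial}
We have $f(r)\le C(1+r)^{3/4}$ for $0\le r\le2\ell$.
\end{proposition}

\begin{proof}
Put $\eta=e^{-36}$ and $r_*=\exp(4/\eta^2)$.

\emph{Step 1. The surface becomes slender at a bounded distance from the nose.} Suppose that $f(y)\ge\eta y$. By concavity $f(r)\ge\eta r$ on $(0,y)$, so $\rho^2/|X|^3\ge\eta^2/(2|X|)$ on this part of $\Gamma$. Since $f(0)\le1$, the second inequality in \eqref{kid} gives
\[
2\ge\frac{\eta^2}2\log|(y,f(y))|,\qquad\text{that is,}\qquad|(y,f(y))|\le r_*.
\]
Consequently $f(r)\le\max\{\eta r,r_*\}$ for all $r$, and $f(r)<\eta r$ for $r\ge r_*$. This proves the proposition for $r\le4r_*$. We may thus assume $\ell>2r_*$.

\emph{Step 2. An integral inequality.} Let $2r_*\le y\le\ell$. Since $k\ge0$, and $\mathrm d\phi\ge\mathrm dr$ on $\Gamma$, \eqref{kid} gives $y^2\ge\int_{r_*}^{2y}k\dd r$. We insert \eqref{ksplit} and use
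\begin{equation}\label{elem}
0\le|X|-r\le\frac{m(r)}2,\qquad0\le1-\frac r{|X|}\le\frac{m(r)}{2r}\qquad\text{on }\Gamma.
\end{equation}
As $\int_{r_*}^{2y}2(y-r)_+\dd r\ge y^2-2yr_*$, we obtain
\[
\int_{y/2}^y\big(R-|y-r|\big)\dd r\le2yr_*+\frac32y\int_{r_*}^{2y}\frac{m(r)}r\dd r.
\]
On $[y/2,y]$ we have $f\ge c:=f(y)/2$. So the left-hand side is at least
\[
\int_0^{y/2}\frac{c^2}{2\tau+c}\dd\tau\ge\frac{f(y)^2}8\log\frac1\eta=\frac92\,y\,m(y).
\]
The function $m(r)/r=(f(r)/r)^2$ is non-increasing. Hence $[y,2y]$ contributes at most $m(y)$ to the integral on the right, and $[r_*,2r_*]$ at most $r_*$. Thus
\[
m(y)\le2r_*+\frac12\int_{2r_*}^y\frac{m(r)}r\dd r.
\]
Gronwall's inequality yields $m(y)\le Cy^{1/2}$ on $[2r_*,\ell]$. On $[\ell,2\ell]$ we use $f\le2f(\ell)$.
\end{proof}

Together with \eqref{blow} and $1-U\le\sigma$, the proposition gives
\begin{equation}\label{long}
\delta\le C\ell^{-1/4},\qquad 1\le CM\sigma\ell^{3/2}.
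\end{equation}
So small $\sigma$ forces large $\ell$, and it suffices to prove the theorems for large $\ell$.

\section{Perturbed integral equalities and a refined growth estimate}\label{S5}

\subsection{The equality away from the ends}

The equation below is an integrated form of the slender body equation of \cite{Se1}, with an error bound.

\begin{proposition}\label{bulk}
For large $\ell$ there are constants $\alpha,\beta$ such that
\begin{equation}\label{reduced}
\big|\Lambda A+\cT A+\mu x^2-\alpha-\beta x\big|\le\delta^{1/4}\qquad\text{on }\{d\ge\sqrt\delta\}.
\end{equation}
Moreover,
\begin{equation}\label{sizes}
0<\mu\le C\Lambda,\qquad b\ge1,\qquad\tfrac15\log\ell\le\Lambda\le\log\ell,\qquad m(\ell)\ge\frac1{\log\ell}.
\end{equation}
In particular $\sigma\to0$ as $\ell\to\infty$.
\end{proposition}

\begin{proof}
\emph{Step 1. Rescaling.} We use the first identity in \eqref{landweber}, in the coordinate $t$ and with $|y|<\ell$. On $N_\pm$ the function $|y-t|$ is affine in $y$, and $0\le R-|y-t|\le1$. On $\Gamma$, differentiating twice shows that
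\[
\int_\Gamma|y-t|\dd s=y^2+2\int_0^y(y-t)\big(\sqrt{1+g'^2}-1\big)\dd t+\text{an affine function of }y.
\]
Put $y=\ell x$, $t=\ell\xi$ and $H(\tau,u)=\delta^{-2}(\sqrt{\tau^2+\delta^2u}-|\tau|)$. After division by $b^2$ we get, with new constants $\alpha,\beta$,
\begin{multline}\label{rescaled}
\int_{-1}^1H(\xi-x,A(\xi))\sqrt{1+\delta^2G'^2}\dd\xi+\frac2{\delta^2}\cJ\big(\sqrt{1+\delta^2G'^2}-1\big)(x)\\
=-\mu x^2+\alpha+\beta x+O(b^{-2}).
\end{multline}

\emph{Step 2. Expansion of the left-hand side.} Let $d=d(x)\ge\sqrt\delta\ge2\delta$. We use \eqref{Gconc} repeatedly. In the integral defining $\cJ$ we have $|x-\xi|\le d(\xi)$. So the second term in \eqref{rescaled} equals $\cJ(G'^2)+O(\delta^2/d^2)$.

In the first term, replacing $\sqrt{1+\delta^2G'^2}$ by $1$ costs at most $\delta\int H|G'|$. Here $0\le H\le2\min\{1/\delta,1/|\xi-x|\}$. For $|\xi-x|\le d/2$ we use $|G'|\le4/d$ and $\int H\le C\Lambda$. Elsewhere we use $H\le4/d$ and $\int|G'|\le4$. The cost is therefore $O(\Lambda\delta/d)$.

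Next, for $0\le u\le4$,
\[
\Big|\partial_uH(\tau,u)-\frac1{2|\tau|}\Big|\le\frac1{|\tau|}\min\Big\{1,\frac{\delta^2}{\tau^2}\Big\}.
\]
With the last bound in \eqref{Gconc}, this gives
\[
\int_{-1}^1\big[H(\xi-x,A(\xi))-H(\xi-x,A(x))\big]\dd\xi=\cL A(x)+O(\delta/d).
\]
Finally, \eqref{window} with $c=\delta G(x)$ and $T=1\pm x$ yields
\[
\int_{-1}^1H(\xi-x,A(x))\dd\xi=\Lambda A(x)+\Phi(A)(x)+O(\delta^2/d^2).
\]
Hence the left-hand side of \eqref{reduced} is $O(\Lambda\sqrt\delta+b^{-2})$.

\emph{Step 3. The size of the parameters.} The second difference at the points $0,\pm\frac12$, together with \eqref{blow}, gives
\[
\mu\le C\Lambda+Cb^{-2}\le C\Lambda+CM\delta^2\mu.
\]
By \eqref{long} the last term can be absorbed for large $\ell$. So $\mu\le C\Lambda$ and $b^{-2}\le CM\Lambda\delta^2$. This proves \eqref{reduced} and $b\ge1$. The bounds on $\Lambda$ follow from $b\ge1$ and \eqref{long}. Lastly, $m(\ell)^2=b^2\delta^2\ge(CM\Lambda)^{-1}\ge(\log\ell)^{-2}$ for large $\ell$.
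\end{proof}

\subsection{The equality near the ends}

We return to the coordinate $r$. Let $\mathrm dV$ be the nonnegative measure which equals $\mathrm d\phi$ on $N_-$ and $\mathrm ds-\mathrm dr$ on $\Gamma$. For $1\le y\le\ell$ define
\[
W(y):=\int_{\gamma\cap\{r<y\}}\Big[\Big(1-\frac r{|X|}\Big)\dd\phi-2\dd V\Big].
\]
Since $|f'(y)|\le3f(y)/y\le Cy^{-1/4}$, Taylor's formula gives
\begin{equation}\label{Wprime}
yW'(y)=\frac{m(y)}2-yf'(y)^2+O\big(m(y)y^{-1/2}\big),\qquad|yW'(y)|\le Cm(y).
\end{equation}

\begin{proposition}\label{ends}
There is an absolute constant $r_1$ such that, for $r_1\le y\le\ell$, we have $\lambda(y)\ge\frac15\log y$ and
\begin{gather}
m(y)\lambda(y)=W(y)-(1-U)y+O\Big(\frac{|W(y)|}{\log y}+y^{-1/2}\Big),\label{endeq}\\
m(y)+|yW'(y)|\le C\Big(\frac{|W(y)|}{\log y}+y^{-1/2}\Big).\label{endineq}
\end{gather}
\end{proposition}

\begin{proof}
By Proposition~\ref{initial} there is an absolute $r_0\ge e^5$ such that $\lambda(y)\ge\frac15\log y$ for $y\ge r_0$. We measure errors by
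\[
m^*(y):=y^{-1/2}+\sup_{1\le r\le2\ell}m(r)\chi(r,y),\qquad\chi(r,y):=\min\Big\{\frac ry,\frac yr\Big\}^{1/2}.
\]
Let $r_0\le y\le\ell$. We split the first integral in \eqref{kid} at $r=y/2$ and $r=3y/2$.

\emph{Step 1. The window.} On $[y/2,3y/2]$ we have $f\le2f(y)$, and \eqref{fconc} gives
\[
|f(r)^2-f(y)^2|\le Cf(y)^2\frac{|r-y|}y,\qquad\frac{\mathrm ds}{\mathrm dr}=1+O\Big(\frac{f(y)^2}{y^2}\Big).
\]
Replacing $f(r)$ by $f(y)$ thus changes $R$ by $O(f(y)^2/y)$. By \eqref{window},
\[
\int_{\{y/2<r<3y/2\}}\big(R-|y-r|\big)\dd\phi=y\,m(y)\big(\lambda(y)+O(1)\big).
\]

\emph{Step 2. The tail.} For $r\ge3y/2$, \eqref{kdef} gives $k\le Cy^2\rho^2/r^3$. On $[1,3\ell/2]$ we have $\mathrm ds\le C\dd r$. The part of $\gamma$ in $\{r\ge3\ell/2\}$ has length at most $C\ell$, and $\rho\le2b$ on it. Hence
\[
\int_{\{r\ge3y/2\}}k\dd\phi\le Cy^2\int_{y}^{2\ell}\frac{m(r)}{r^2}\dd r+Cy^2\frac{m(\ell)}\ell\le Cy\,m^*(y).
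\]

\emph{Step 3. The head and the remaining terms.} On $\{r<3y/2\}$ we use \eqref{ksplit}. By the definition of $W$,
\[
\int_{\{r<y\}}\Big[2(y-r)-y\Big(1-\frac r{|X|}\Big)\Big]\dd\phi=y^2-yW(y)-2\int_{\{r<y\}}r\dd V.
\]
It remains to bound the four terms
\begin{gather*}
\int_{\{r<y\}}r\dd V,\qquad\int_{\{r\le y/2\}}\big(R-|y-r|\big)\dd\phi,\\
\int_{\{r<3y/2\}}\big(|X|-r\big)\dd\phi,\qquad y\int_{\{y\le r<3y/2\}}\Big(1-\frac r{|X|}\Big)\dd\phi.
\end{gather*}
The part of $\gamma$ in $\{r\le1\}$ is bounded and has bounded length, so it contributes $O(1)$. For $r\ge1$ we use \eqref{elem}, the bound $r\dd V\le Cm\dd r$, and $R-|y-r|\le f(r)^2/y\le m(r)$ for $r\le y/2$. Each of the four terms is then at most $C+C\int_1^{3y/2}m\le Cy\,m^*(y)$ in absolute value. Dividing \eqref{kid} by $y$, we conclude that
\begin{equation}\label{endstar}
m(y)\lambda(y)=W(y)-(1-U)y+O(m^*(y)).
\end{equation}

\emph{Step 4. The bound for $m^*$.} Let $r_1\ge r_0$ and $r,y\in[r_1,\ell]$. The definition of $m^*$ and \eqref{Wprime} give
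\[
\chi(r,y)\,m^*(r)\le m^*(y),\qquad\chi(r,y)\,|W(r)-W(y)|\le Cm^*(y).
\]
Also $\chi(r,y)/\log r\le1/\log y$, because $\sqrt r/\log r$ increases for $r\ge e^2$. Using \eqref{endstar} at $r$ and $U<1$, we find
\[
m(r)\chi(r,y)\le\frac{5|W(y)|}{\log y}+\frac{C}{\log r_1}m^*(y).
\]
For $r\ge\ell$ we have $m(r)\chi(r,y)\le4m(\ell)\chi(\ell,y)$. For $1\le r\le r_1$ we have $m(r)\chi(r,y)\le Cr_1y^{-1/2}$. The constants $C$ do not depend on $r_1$. Taking the supremum and fixing $r_1$ large, we obtain
\[
m^*(y)\le C\Big(\frac{|W(y)|}{\log y}+y^{-1/2}\Big).
\]
Now \eqref{endeq} and \eqref{endineq} follow from \eqref{endstar} and \eqref{Wprime}.
\end{proof}

\subsection{The refined growth estimate and the drag}

\begin{proposition}\label{refined}
There is an absolute constant $C_1\ge4$ such that, for large $\ell$,
\begin{equation}\label{endbound}
A\le C_1\big(d+\sqrt\delta\big)\qquad\text{on }[-1,1].
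\end{equation}
Moreover,
\begin{gather}
2\Lambda=\log\ell+O(\log\log\ell),\qquad W(\ell)=\big(\Lambda+\mu+O(1)\big)m(\ell),\label{middle}\\
\frac D{\pi b^2\delta^2}=\frac34\mu\int_{-1}^1A-\frac3{32}\int_{\{d\ge\sqrt\delta\}}A'^2+O(\delta^{1/4}).\label{drag}
\end{gather}
\end{proposition}

\begin{proof}
\emph{Step 1. Integration from the nose.} We have $|W(r_1)|\le C$. Gronwall's inequality and \eqref{endineq} give $|W(y)|\le C(\log y)^C$, and hence
\begin{equation}\label{polylog}
m\le C(\log\ell)^C\qquad\text{on }[1,\ell].
\end{equation}
Since $2\Lambda=\log\ell-\log m(\ell)$, the first claim in \eqref{middle} follows from \eqref{polylog} and \eqref{sizes}. The second follows from \eqref{endeq} at $y=\ell$ and \eqref{sizes}.

\emph{Step 2. Integration from the middle.} On $[\sqrt\ell,\ell]$, Gronwall's inequality gives
\[
|W|\le C\big(|W(\ell)|+\ell^{-1/4}\big)\le C\Lambda\,m(\ell).
\]
By \eqref{endineq}, $m\le Cm(\ell)$ on this interval. Together with the same bound for the reflected flow, this says that $A\le Cd$ for $d\ge\ell^{-1/2}$. For smaller $d$, \eqref{fconc} gives $A\le C\ell^{-1/2}\le C\sqrt\delta$. This proves \eqref{endbound}.

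\emph{Step 3. The drag.} By \eqref{vir},
\[
4D\ell=3\pi(1-U)\int_{-\ell}^\ell g^2\dd t-3\pi U\int_{-\ell}^\ell g^2\big(\sqrt{1+g'^2}-1\big)\dd t+O(1).
\]
We divide by $4\pi\ell b^2\delta^2$, which is at least $\ell(\log\ell)^{-2}$. In the second integral, the set $\{\ell-|t|\le\ell\sqrt\delta\}$ contributes at most $C+C\ell\sqrt\delta(\log\ell)^C$, by \eqref{fconc} and \eqref{polylog}. After the division this is $O(\delta^{1/4})$. On the rest of the interval $g'^2\le4\delta$ and $|A'|\le4C_1$, and the integrand equals $\frac18b^2\delta^2A'^2(1+O(\delta))$. Since $U=1+O(\Lambda\delta^2)$, we obtain \eqref{drag}.
\end{proof}

\section{Asymptotics and rigidity of the free boundary}\label{S6}

\subsection{Stability of the reduced equation}

Fix $\delta$ and $\Lambda=\log(1/\delta)$. We call $(A,\mu)\in\cC\times\mathbb R$ an \emph{$\omega$-solution} if $A$ satisfies \eqref{endbound}, and \eqref{reduced} holds for some $\alpha,\beta$ with $\omega$ in place of $\delta^{1/4}$. By Section~\ref{S5}, a long cavity gives a $\delta^{1/4}$-solution.

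\begin{proposition}\label{stability}
There is an absolute $\theta\in(0,\frac14]$ such that, for small $\delta$ and $\omega\le1$, any two $\omega$-solutions satisfy
\[
\Lambda\max|A-\tilde A|+|\mu-\tilde\mu|\le C\big(\omega+\Lambda\delta^\theta\big).
\]
\end{proposition}

\begin{proof}
Let $\theta=\min\{1/4,1/(48C_0)\}$, $e=A-\tilde A$ and $E=\max|e|$. Suppose first that $E>\delta^\theta$. On the interval $I=\{d\ge\delta^{2\theta}\}$, Lemma~\ref{diff}(i) gives
\[
|\cT A-\cT\tilde A|\le C_0E(\log8+3\theta\Lambda)\le4C_0\theta\Lambda E.
\]
Subtracting the two equations, we find a polynomial $p$ of degree at most two with
\[
|e-p|\le4C_0\theta E+2\omega/\Lambda\qquad\text{on }I.
\]
Outside $I$ and at its endpoints, \eqref{endbound} gives $|e|\le2C_1\delta^{2\theta}\le2C_1\delta^\theta E$. Also $e(0)=0$. So at the midpoint and the endpoints of $I$,
\[
|p|\le Z:=\big(4C_0\theta+2C_1\delta^\theta\big)E+2\omega/\Lambda.
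\]
Lagrange interpolation gives $|p|\le2Z$ on $I$. Hence $E\le3Z\le E/2+6\omega/\Lambda$ for small $\delta$.

In all cases, therefore, $E\le E_0:=\delta^\theta+12\omega/\Lambda$. Now apply Lemma~\ref{diff}(i) with $E_0$ at the points $0,\pm\frac12$, and take the second difference of the two equations. This gives $|\mu-\tilde\mu|\le C(\Lambda E_0+\omega)$.
\end{proof}

\subsection{Approximate solutions of every order}

For an integer $i$, let $\cS^i$ be the space of even functions $u\in C^\infty((-1,1))$ such that
\[
|u^{(j)}|\le C_{j,\varepsilon}\,d^{\,i-j-\varepsilon}\qquad\text{for all }j\ge0\text{ and }\varepsilon\in(0,1).
\]
Then $\cS^i\cS^{i'}\subset\cS^{i+i'}$ and $w^{\pm1}\in\cS^{\pm1}$. If $u,v\in\cS^1$, then $u'v'$ and $uv''$ belong to $\cS^0$. In this subsection constants may depend on the functions and indices involved, but not on $\delta$.

\begin{lemma}\label{classes}
We have $\cL\cS^1\subset\mathbb R+\cS^1$ and $\cJ\cS^{-1}\subset\mathbb R+\cS^1$.
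\end{lemma}

\begin{proof}
Both operators preserve evenness. So it suffices to bound the $j$-th derivative of the image by $Cd^{1-j-\varepsilon}$ for $j\ge1$. For $\cJ$ this follows from $(\cJ u)'=\int_0^xu$.

Let $u\in\cS^1$, fix $x_0$, and put $h=d(x_0)/2$. For $x$ near $x_0$,
\[
2\cL u(x)=\int_{-h}^h\frac{u(x+\tau)-u(x)}{|\tau|}\dd\tau-u(x)\log\frac{w(x)}{h^2}+\int_{\{|\xi-x|>h\}}\frac{u(\xi)}{|\xi-x|}\dd\xi.
\]
Differentiate $j$ times at $x_0$. The first two terms give $O(h^{1-j-\varepsilon})$, by the mean value theorem and Leibniz' rule. The third gives boundary terms of size $|u^{(i)}(x_0\pm h)|h^{i-j}$ with $i<j$, and an integral bounded by
\[
C\int_{\{|\xi-x_0|>h\}}\frac{|u(\xi)|}{|\xi-x_0|^{j+1}}\dd\xi.
\]
On this set $d(\xi)\le3|\xi-x_0|$, so $|u(\xi)|\le C|\xi-x_0|^{1-\varepsilon}$. All these terms are thus $O(h^{1-j-\varepsilon})$.
\end{proof}

We define $P_j\in\cS^1$ recursively, starting from $P_0=w$. Insert the formal series $B=\sum z^jP_j$ into
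\[
\cT B=\Phi(B)+\cL B+\cJ\Big(\frac{B'^2}{4B}\Big).
\]
Since $P_i/w\in\cS^0$, the coefficients of $\Phi(B)$ lie in $\cS^1$ and those of $B'^2/(4B)$ in $\cS^{-1}$. By Lemma~\ref{classes}, the coefficient $T_j$ of $z^j$ in $\cT B$ lies in $\mathbb R+\cS^1$. It depends only on $P_0,\dots,P_j$. We set
\begin{equation}\label{recursion}
\mu_j:=T_j(0)-T_j(1),\qquad P_{j+1}:=T_j(0)-\mu_jx^2-T_j.
\end{equation}
Then $P_{j+1}$ vanishes at $0$ and $\pm1$, and so belongs to $\cS^1$.

\begin{lemma}\label{approx}
Let $n\ge1$, $B=\sum_{j=0}^n\Lambda^{-j}P_j$ and $\hat\mu=\Lambda+\sum_{j=0}^{n-1}\mu_j\Lambda^{-j}$. For small $\delta$ there is an even $\hat A\in\cC$ such that $(\hat A,\hat\mu)$ is a $C\Lambda^{-n}$-solution and
\begin{equation}\label{hatB}
\hat A\le4d,\qquad\max|\hat A-B|\le C\Lambda^{-2n},\qquad\|\hat A'-B'\|_{L^2}\le C\Lambda^{-n}.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1. Construction.} Let $h=\Lambda^{-4n}$ and $B_z=\sum_{j=0}^nz^jP_j$. We use the bounds defining $\cS^i$ with $\varepsilon=1/(8n)$. For $0\le z\le1/\Lambda$ they give, on $\{d\ge h\}$,
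\begin{equation}\label{Bz}
\Big|\frac{B_z}w-1\Big|+|B_z'-w'|+\big|2B_zB_z''-B_z'^2+4\big|\le C\Lambda^{-1/2}.
\end{equation}
So $B$ is positive and $\sqrt B$ is concave on this interval. Define $\hat A=B$ for $d\ge h$, and $\hat A=B(1-h)\,d^2/h^2$ for $d\le h$.

By \eqref{Bz}, $-hB'(1-h)\le2B(1-h)$. Hence $\sqrt{\hat A}$ is concave on $[-1,1]$, and $\hat A\in\cC$. Also $\hat A\le4d$. On $\{d\le h\}$ both $\hat A$ and $B$ are $O(d^{1/2})$ and have derivatives $O(d^{-1/4})$. This gives \eqref{hatB}.

\emph{Step 2. The error.} By \eqref{recursion}, the function
\[
\Lambda B+\sum_{j<n}\Lambda^{-j}T_j+\hat\mu x^2
\]
is constant. In view of \eqref{hatB}, it remains to show that $\cT\hat A-\sum_{j<n}\Lambda^{-j}T_j=O(\Lambda^{-n})$. We treat the three parts of $\cT$ separately, using
\[
\sup|\cL u|\le C\|u'\|_{L^2},\qquad\sup|\cJ u|\le\int_{-1}^1d\,|u|.
\]
For $\cL$ the claim follows from \eqref{hatB} and $P_n'\in L^2$.

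For the other two parts we apply Taylor's formula in $z$ on $\{d\ge h\}$. There $\frac12\le B_z/w\le2$, and therefore
\[
|\partial_z^n\Phi(B_z)|\le C,\qquad\Big|\partial_z^n\frac{B_z'^2}{4B_z}\Big|\le Cd^{-3/2}.
\]
So the remainders contribute $O(\Lambda^{-n})$. On $\{d\le h\}$, the function $\Phi(\hat A)$ and the formal coefficients of $\Phi$ are $O(h^{1/2})$, while $\hat A'^2/(4\hat A)$ and the corresponding coefficients are $O(d^{-3/2})$. This set thus contributes $O(h^{1/2})$.
\end{proof}

\subsection{Proof of the expansions and of rigidity}

\begin{proof}[Proof of Theorem~\ref{T2}]
Apply Proposition~\ref{stability} to $(A,\mu)$ and $(\hat A,\hat\mu)$. We get
\[
\max|A-\hat A|\le C\Lambda^{-n-1},\qquad|\mu-\hat\mu|\le C\Lambda^{-n}.
\]
With \eqref{hatB} this gives the expansion of $A$. The claim on $\max A$ follows from $\max\hat A=1$. The expansion of $\sigma$ follows from $\sigma=2\mu\delta^2(1+O(\Lambda\delta^2))$.

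Next we use \eqref{drag}, Lemma~\ref{diff}(ii) with $h=\sqrt\delta$ and $E=C\Lambda^{-n-1}$, and \eqref{hatB}. Since $|\hat A'|\le8$, they give
\[
\frac D{\pi b^2\delta^2}=\frac34\hat\mu\int_{-1}^1B-\frac3{32}\int_{-1}^1B'^2+O(\Lambda^{-n}).
\]
As $\int w=\frac43$, this is an expansion of the stated form.

It remains to compute the first coefficients. Let $S=(1+x)\log(1+x)+(1-x)\log(1-x)$, so that $S''=2/w$. Then
\[
\Phi(w)=\big(\tfrac12+\log2\big)w,\qquad\cL w=\frac{3x^2-1}2,\qquad\cJ\Big(\frac{x^2}{w}\Big)=\frac{S-x^2}2.
\]
Hence $T_0=w\log2+\frac12(x^2+S)$. By \eqref{recursion}, $\mu_0=-\frac12$ and $P_1=x^2\log2-\frac12S$. Finally $\int P_1=1-\frac43\log2$ and $\int w'^2=\frac83$, so
\[
c_0=\mu_0+\frac34\int_{-1}^1P_1-\frac14=-\log2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
Theorem~\ref{T2} with $n=1$ gives $A=w+O(1/\Lambda)$ and
\[
\sigma=\delta^2\big(2\Lambda-1+O(\Lambda^{-1})\big),\qquad\frac{\pi\sigma b^2}{2D}=1+\frac{2\log2-1}{2\Lambda}+O(\Lambda^{-2}).
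\]
Taking logarithms in the first relation, we find
\begin{equation}\label{LambdaL}
2\Lambda=L+\log L+O\Big(\frac{\log L}L\Big).
\end{equation}
We insert this into the second relation and into $\ell^2=b^2/\delta^2=b^2\sigma^{-1}(2\Lambda-1+O(\Lambda^{-1}))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
We may assume $\tilde\delta\le\delta$. By \eqref{LambdaL}, the difference $\Delta:=\tilde\Lambda-\Lambda\ge0$ tends to zero with $\sigma$. Both $(A,\mu)$ and $(\tilde A,\tilde\mu)$ are $\omega$-solutions for the parameter $\delta$, with $\omega=\delta^{1/4}+4\Delta$. Proposition~\ref{stability} yields
\begin{equation}\label{twoflows}
\Lambda\max|A-\tilde A|+|\mu-\tilde\mu|\le C\big(\Delta+\Lambda\delta^\theta\big).
\end{equation}
The two flows have the same $U$, so $\mu\delta^2=\tilde\mu\tilde\delta^2$. Since $\mu,\tilde\mu=\Lambda+O(1)$, it follows that
\[
2\Delta=\log\frac{\tilde\mu}\mu\le\frac{C\Delta}\Lambda+C\delta^\theta.
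\]
Hence $\Delta\le C\delta^\theta$. By \eqref{twoflows}, $\max|A-\tilde A|\le C\delta^\theta$ and $|\mu-\tilde\mu|\le C\Lambda\delta^\theta$.

Now compare \eqref{drag} for the two flows. The set $\{\tilde\delta^{1/2}\le d\le\delta^{1/2}\}$ contributes $O(\sqrt\delta)$ to $\int\tilde A'^2$. By Lemma~\ref{diff}(ii), the two right-hand sides therefore differ by $O(\Lambda\delta^\theta)$. Both equal $\Lambda+O(1)$, and $\tilde\delta/\delta=1+O(\delta^\theta)$. Thus $\tilde D/\tilde b^2=(1+O(\delta^\theta))D/b^2$, and the same holds with lengths in place of radii. Since $\delta\le\sqrt\sigma$, the theorem holds with $\kappa=\theta/2$.
\end{proof}

\subsection{A Tauberian step and the profile at all scales}

In \cite{LLWX} a separate argument, which needs a concave nose, keeps the analogue of $W$ away from zero. For a finite cavity $W(\ell)$ is already known, and we can integrate towards the nose.

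\begin{proof}[Proof of Theorem~\ref{T4}]
By reflection it suffices to consider the front half of the cavity.

\emph{Step 1. The data in the middle.} Put $c_*=W(\ell)/\sqrt{\log\ell}$. Theorem~\ref{T2} gives $\mu=\Lambda+O(1)$ and $D=\pi m(\ell)^2(\Lambda+O(1))$. With \eqref{middle} we obtain
\begin{equation}\label{cstar}
c_*=\sqrt{\frac{2D}\pi}\Big[1+O\Big(\frac1{\sqrt{\log\ell}}\Big)\Big],\qquad(1-U)\ell=\frac{c_*}2\sqrt{\log\ell}\,\Big[1+O\Big(\frac1{\log\ell}\Big)\Big].
\end{equation}
In particular $(2M)^{-1/2}\le c_*\le2$ for large $\ell$. We take $r_M\ge2r_1$ large, so that in particular $c_*\sqrt{\log r_M}\ge4$, and we assume $\ell>r_M$.

For $r_M\le y\le\ell$ we shall use the implication
\begin{equation}\label{loglog}
1\le m(y)\lambda(y)\le8\sqrt{\log y}\quad\Longrightarrow\quad2\lambda(y)=\log y+O(\log\log y).
\end{equation}
Indeed, the upper bound and $\lambda\ge\frac15\log y$ give $m\le1$. Since $2\lambda=\log y-\log m$, the lower bound then gives $2\le m\log y+1$. So $1/\log y\le m\le1$.

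\emph{Step 2. The differential equation for $W$.} Let $[y_0,\ell]$ be the largest interval in $[r_M,\ell]$ with right endpoint $\ell$ on which
\[
\frac12\le\frac{W(y)}{c_*\sqrt{\log y}}\le2.
\]
Put $\zeta=1/\log y+\sqrt{y/\ell}$. We claim that on this interval
\begin{equation}\label{ode}
\frac{yW'(y)}{W(y)}=\frac{1+O(\sqrt\zeta)}{2\log y}.
\end{equation}
If $\zeta$ exceeds a fixed small absolute constant, this follows from \eqref{endineq}. So let $\zeta$ be small; in particular $2y\le\ell$.

By \eqref{cstar} and $\log\ell/\log y\le\ell/y$, we have $(1-U)y\le C\zeta W(y)$. By \eqref{endineq} and Gronwall's inequality, $W(r)=W(y)(1+O(\zeta))$ on $[y/2,2y]$. Hence \eqref{endeq} gives
\begin{equation}\label{local}
m(r)\lambda(r)=W(y)\big(1+O(\zeta)\big)\qquad\text{for }y/2\le r\le2y.
\end{equation}
On this interval $\lambda(r)=\lambda(y)+O(1)$ by concavity. It follows that $m(r)=m(y)(1+O(\zeta))$, that is,
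\[
f(r)=f(y)\sqrt{r/y}\,\big(1+O(\zeta)\big).
\]
Since $f$ is concave, $f'(y)$ lies between its forward and backward difference quotients with step $y\sqrt\zeta$. Therefore $yf'(y)/f(y)=\frac12+O(\sqrt\zeta)$, and \eqref{Wprime} becomes
\[
yW'(y)=\tfrac14m(y)\big(1+O(\sqrt\zeta)\big).
\]
By \eqref{local} and \eqref{loglog}, $m(y)=2W(y)(1+O(\sqrt\zeta))/\log y$. This proves \eqref{ode}.

\emph{Step 3. Integration.} We have
\[
\int_y^\ell\frac{\sqrt{\zeta(r)}}{r\log r}\dd r\le\frac2{\sqrt{\log y}}+\frac4{\log y}.
\]
So \eqref{ode} gives $W(y)=c_*\sqrt{\log y}\,(1+O((\log y)^{-1/2}))$ on $[y_0,\ell]$. For large $r_M$ this improves the inequalities defining $y_0$, and hence $y_0=r_M$.

Moreover,
\[
0\le\frac y\ell\Big(\sqrt{\frac{\log\ell}{\log y}}-1\Big)\le\frac y\ell\cdot\frac{\log(\ell/y)}{\log y}\le\frac1{\log y}.
\]
From \eqref{endeq} and \eqref{cstar} we now obtain
\[
m(y)\lambda(y)=c_*\sqrt{\log y}\,\Big[1-\frac y{2\ell}+O\Big(\frac1{\sqrt{\log y}}\Big)\Big]\qquad\text{on }[r_M,\ell].
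\]
Thus \eqref{loglog} applies on the whole interval, and
\[
f(y)^2=\frac{2c_*\,y\,\big(1-y/(2\ell)\big)}{\sqrt{\log y}}\Big[1+O\Big(\frac1{\sqrt{\log y}}\Big)\Big].
\]
For $y=\ell-|t|$ we have $y(1-y/(2\ell))=(\ell^2-t^2)/(2\ell)$. The theorem follows from \eqref{cstar}.
\end{proof}

\end{document}
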